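\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\subjclass[2020]{37E10, 37E45, 11A55, 28A80}
\thanks{{\it Keywords}: Arnold tongues, continued fractions, exponent of convergence, fat fractals}

\title[]{Widths of Arnold tongues and\\ the fat fractal exponent of the sine family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ecke, Farmer and Umberger (1989) conjectured, on numerical evidence, that the parameters with irrational rotation number in the subcritical sine family of circle maps form a fat fractal of exponent $2/3$. We prove this conjecture in the whole subcritical range. More precisely, we show that the width of the tongue of rotation number $p/q=[a_1,\ldots,a_m]$ lies between
\[c_mq^{-3}\quad\text{and}\quad C_mq^{-3},\]
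where $c_m>0$ and $C_m$ tends to zero faster than exponentially. It also follows that the pure power law fails by more than any power of the logarithm. The upper bound has a sharp extension to trigonometric polynomials of any degree.
\end{abstract}

\maketitle

\section{Introduction}
Let $\varphi$ be a non-constant real trigonometric polynomial of period $1$ with $\varphi'>-1$ on $\mathbb R$. For each $t\in\mathbb R$ the map
\[f_t(x)=x+t+\varphi(x)\]
is the lift of a circle diffeomorphism, and its rotation number is a continuous non-decreasing function of $t$. The parameters with a given rational rotation number $p/q$ form a compact interval $W(p/q)$, called a {\it tongue}. The basic example is the {\it sine family} of Arnold \cite{Arn61},
\[\varphi(x)=\frac{\kappa}{2\pi}\sin 2\pi x,\qquad 0<\kappa<1.\]
Herman \cite{Her77} proved that the complement of the tongues has positive Lebesgue measure. At the critical value $\kappa=1$ the complement has measure zero by a theorem of \'Swi\c atek \cite{Swi88}, and Graczyk and \'Swi\c atek \cite{GraSwi96} showed that its Hausdorff dimension lies in $[1/3,1)$.

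Hausdorff dimension does not distinguish between sets of positive measure. For such sets Farmer \cite{Far85} proposed to study the total length of the small gaps. In our setting this is
\[\Delta(\epsilon)=\sum_{\substack{p/q\in[0,1)\\ |W(p/q)|<\epsilon}}|W(p/q)|,\]
where $|\cdot|$ denotes length and all fractions are in lowest terms. The {\it fat fractal exponent} is the limit of $\log\Delta(\epsilon)/\log\epsilon$ as $\epsilon\to0$, if it exists. Ecke, Farmer and Umberger \cite{EFU89} observed numerically that the widths of the tongues of the sine family scale as $q^{-3}$ for fixed $p$. They were led to the conjecture that the fat fractal exponent equals $2/3$ for every $\kappa\in(0,1)$.

The $q^{-3}$ law was studied rigorously by Jonker \cite{Jon90} and Graczyk \cite{Gra91} for sequences of fractions which approach a fixed rational number. See also Davie \cite{Dav96} for asymptotics in the sine family. More recently, Goncharuk and Gorbovickis \cite{GonGor23} used renormalization to study the scaling of complex analogues of the tongues. The conjecture requires control of all fractions at once, and even a uniform bound $|W(p/q)|\leq Cq^{-3}$ would only give $\Delta(\epsilon)\leq C\epsilon^{1/3}$. One has to show in addition that very few fractions come close to this bound. Our first result settles the conjecture.

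\begin{theorem}\label{main}
For the sine family with any $\kappa\in(0,1)$, the series $\sum_{p/q\in[0,1)}|W(p/q)|^s$ converges if and only if $s>1/3$, and
\[\lim_{\epsilon\to0}\frac{\log\Delta(\epsilon)}{\log\epsilon}=\frac23.\]
On the other hand, $\Delta(\epsilon)/(\epsilon^{2/3}|\log\epsilon|^j)\to\infty$ as $\epsilon\to0$ for every $j\geq0$.
\end{theorem}

Each $p/q\in(0,1)$ has a unique continued fraction expansion $[a_1,\ldots,a_m]$ with $a_m\geq2$. We call $m$ the {\it length} of $p/q$, and assign length $0$ to integers. Theorem~\ref{main} is derived from the following estimates of individual tongues.

\begin{theorem}\label{width}
Let $\varphi$ be of degree $N$, and put $\gamma=1/(2N-1)$. There exist positive numbers $c_m$ $(m\geq1)$ and $C_A$ $(A>1)$ such that
\[c_m\,q^{-3}\leq|W(p/q)|\leq C_A\,A^{-m}q^{-2-\gamma}\]
for every $A>1$ and every $p/q\in(0,1)$ of length $m$.
\end{theorem}

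For the sine family we have $\gamma=1$. In this case the $q^{-3}$ law holds on a set of fractions exactly when their lengths are bounded. The exponent $2+\gamma$ is sharp for every $N$. Indeed, for $\varphi(x)=\kappa\sin^{2N}\pi x$ with small $\kappa>0$ the fat fractal exponent is $2N/(4N-1)$, as we check in Section~5. So the value $2/3$ is not shared by all analytic families.

Section~2 contains notation and classical distortion estimates. In Section~3 we show that $f_t^q-p$ differs from the identity by less than any power of the largest gap in a periodic orbit. This combines the Schwarzian derivative estimates of Herman \cite{Her79} and Yoccoz \cite{Yoc84} with the interpolating vector fields of Gelfreich and Vieiro \cite{GelVie18}. In Section~4 we prove that near-tangencies of the iterates with the diagonal have order at most $2N$, uniformly over all periods and scales. For this we adapt Fatou's argument that each cycle of parabolic petals attracts a critical value (see \cite{Mil06}) to petals which exist only approximately. The use of critical values to exclude degeneracy in parabolic limits goes back to Epstein \cite{Eps93} and Shishikura \cite{Shi98}. The theorems are proved in Section~5.

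\section{Notations}
The letters $C$ and $c$ denote positive constants which depend only on $\varphi$, unless otherwise stated, and may change from line to line. A subscript indicates further dependence. We write $a\asymp b$ if $c\leq a/b\leq C$. The derivative in the phase variable is denoted by $D$.

In Sections~2--4 we fix $p/q=[a_1,\ldots,a_m]\in(0,1)$ and $t\in W(p/q)$, and write $f=f_t$. Let $p_n/q_n$ be the convergents, starting from $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Then
\begin{equation}\label{prod}
a_1\cdots a_m\leq q\leq 2^ma_1\cdots a_m.
\end{equation}
The numbers $d_n=|q_np-p_nq|$ are the remainders in the Euclidean algorithm:
\[d_{-1}=q,\quad d_{n-1}=a_{n+1}d_n+d_{n+1},\quad d_{m-1}=1,\quad d_m=0.\]
By the three distance theorem, for $0\leq n\leq m$ any two consecutive elements of
\begin{equation}\label{gaps}
\{ip+jq\colon 0\leq i<q_n,\ j\in\mathbb Z\}
\end{equation}
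differ by $d_{n-1}$ or by $d_{n-1}+d_n$.

Lift a periodic orbit to an increasing sequence $(x_k)_{k\in\mathbb Z}$, so that $f(x_k)=x_{k+p}$ and $x_{k+q}=x_k+1$. We call $I(k,d)=[x_k,x_{k+d}]$ a {\it $d$-block}, and call a $1$-block a {\it cell}. Put $\ell(x)=x_{k+1}-x_k$ for $x\in[x_k,x_{k+1})$, and
\[M=\max_k\ell(x_k),\qquad \sigma=\sum_{k=0}^{q-1}\frac1{\ell(x_k)}.\]
The maps $f^i+j$ $(i,j\in\mathbb Z)$ commute. Such a map sends $x_k$ to $x_{k+ip+jq}$, and so has no real fixed point unless $ip+jq=0$. Set
\[g_n=f^{q_n}-p_n,\qquad v_n(x)=|g_n(x)-x|,\qquad G=g_m=f^q-p.\]
Then $g_n(x_k)=x_{k+(-1)^nd_n}$, and $G$ preserves each cell.

We recall the estimates of Denjoy in this setting. Let $0\leq n\leq m$, and let $J$ be a block of at most $4d_{n-1}$ cells. By \eqref{gaps}, the intervals $f^i(J)$, $0\leq i<q_n$, overlap boundedly modulo $1$. Since $\log Df$ is Lipschitz,
\begin{equation}\label{dist}
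\sum_{i<q_n}|f^i(J)|\leq C,\qquad Df^i(x)\asymp\frac{|f^i(J)|}{|J|}\quad(x\in J,\ 0\leq i\leq q_n).
\end{equation}
Given $x,y\in\mathbb R$, there are $0\leq i<q_n$ and $j\in\mathbb Z$ such that $f^i(x)+j$ and $y$ lie in one such block. Hence
\begin{equation}\label{transport}
Dg_n(y)\asymp Dg_n(f^i(x))=Dg_n(x)\frac{Df^i(g_n(x))}{Df^i(x)}\asymp Dg_n(x).
\end{equation}
As $Dg_n$ takes the value $1$, we obtain $Dg_n\asymp1$. Consequently, for $-1\leq n\leq m-1$, any two $d_n$-blocks which meet have comparable lengths, and
\begin{equation}\label{vn}
v_n(x)\asymp|J|\quad\text{for every $d_n$-block $J$ and every $x\in J$.}
\end{equation}
Since $d_{n-2}\geq2d_n$, each $d_n$-block lies in a $d_{n-2}$-block together with an adjacent one. Therefore there is $\lambda\in(0,1)$, depending only on $\varphi$, such that
\begin{equation}\label{decay}
M\leq C\lambda^m.
\end{equation}
Finally, \eqref{dist} with $n=m$ gives
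\begin{equation}\label{speed}
\partial_tG(x)=\sum_{i=1}^qDf^{q-i}(f^i(x))\asymp\ell(x)\,\sigma.
\end{equation}

\section{Closeness of the return map to the identity}
We first extend the distortion estimates to complex discs. The first assertion of the next lemma is standard (see \cite{Yoc02}).

\begin{lemma}\label{complex}
Let $x\in\mathbb R$, $r>0$ and $T\geq1$. Suppose that $E=r\sum_{i<T}Df^i(x)$ is smaller than a suitable constant $c$. Let $F=f^i+j$ with $0\leq i\leq T$ and $j\in\mathbb Z$. Then
\[\left|\frac{DF(z)}{DF(x)}-1\right|\leq CE\leq\frac1{10}\quad\text{for }|z-x|\leq r.\]
If moreover $F$ has no real fixed point, then
\[|F(z)-z|\geq\tfrac12|F(x)-x|-CEr\quad\text{for }|z-x|\leq r/4.\]
\end{lemma}

\begin{proof}
If the first assertion holds for all $i'<i$, then $|f^{i'}(z)-f^{i'}(x)|\leq2rDf^{i'}(x)$ for these $i'$. The function $\log Df$ is Lipschitz on a strip around $\mathbb R$, and so the assertion holds for $i$.

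Put $h(z)=F(z)-z$ and $\mu=DF(x)$. For $|z-x|\leq r$ we have
\[|h(z)-h(x)-(\mu-1)(z-x)|\leq CE\mu r\leq CEr+\tfrac1{10}|\mu-1|r.\]
If $F$ has no real fixed point, then $h(x-r)$, $h(x)$ and $h(x+r)$ have the same sign. Hence $\frac9{10}|\mu-1|r\leq|h(x)|+CEr$. Inserting this in the displayed inequality with $|z-x|\leq r/4$ yields the second assertion.
\end{proof}

The real part of the next lemma is the argument of Yoccoz \cite{Yoc84}.

\begin{lemma}\label{schwarz}
Let $x\in\mathbb R$ and $0\leq j\leq q$. On the disc $|z-x|\leq c\,\ell(x)M^{-1/2}$ the derivative $Df^j$ does not vanish, and
\[|D\log Df^j(z)|\leq CM^{1/2}/\ell(x).\]
\end{lemma}

\begin{proof}
Put $\eta_j=D\log Df^j$ and $b=M^{1/2}/\ell(x)$. The Schwarzian derivative satisfies
\[Sf^j=D\eta_j-\tfrac12\eta_j^2=\sum_{i<j}(Sf\circ f^i)(Df^i)^2.\]
By \eqref{dist} we have $Df^i(x)\asymp\ell(f^i(x))/\ell(x)$ for $0\leq i\leq2q$, and so $\sum_{i<2q}Df^i(x)^2\leq Cb^2$. At a real maximum point of the periodic function $\eta_j^2$ we have $\eta_j^2=-2Sf^j$. Thus $|\eta_j|\leq CM^{1/2}/\min\ell$ on $\mathbb R$ for $j\leq2q$. Modulo $1$ we can write $x=f^i(y)$, with $0\leq i<q$ and $y$ in a shortest cell. The identity
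\[\eta_j(x)Df^i(y)=\eta_{i+j}(y)-\eta_i(y)\]
then gives $|\eta_j(x)|\leq C_1b$ for $j\leq q$.

We show by induction on $j$ that $|\eta_j|\leq2C_1b$ on $|z-x|\leq c/b$, provided $c$ is small. Suppose this is known for all $i<j$. Then $|Df^i(z)|\leq2Df^i(x)$ and $|\operatorname{Im}f^i(z)|\leq Cc$ on the disc. Hence $Df^j\neq0$ and $|Sf^j|\leq C_2b^2$ there. Along a radius, as long as $|\eta_j|\leq2C_1b$, we have $|D\eta_j|\leq(C_2+2C_1^2)b^2$. So $\eta_j$ changes by less than $C_1b$ along the whole radius.
\end{proof}

Let $g=f^i+j$, where $ip+jq=1$ and $1\leq i<q$. This map sends $x_k$ to $x_{k+1}$. By Lemma~\ref{schwarz}, the functions $\log Df^j$ with $j\leq q$ oscillate by at most $CM^{1/2}$ on each cell. Repeating \eqref{transport} for $g$ with this improved bound, we obtain
\begin{equation}\label{g}
|\log Dg(x)|\leq CM^{1/2},\qquad v(x):=g(x)-x\asymp\ell(x)\qquad(x\in\mathbb R).
\end{equation}

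\begin{lemma}\label{flat}
For every $K\geq1$ and $x\in\mathbb R$ we have $|G(x)-x|\leq C_KM^Kv(x)$.
\end{lemma}

\begin{proof}
Put $\omega=M^{1/4}$. It suffices to prove the bound $C_K\omega^Kv(x)$ for every integer $K\geq1$. Since $|G(x)-x|\leq\ell(x)$, we may assume that $\omega$ is small in terms of $K$.

Fix $x$ and write $v=v(x)$. By Lemma~\ref{schwarz} and \eqref{g}, on the disc $|z-x|\leq v/\omega$ we have
\[|Dg(z)-1|\leq C\omega,\qquad|g(z)-z|\leq Cv,\qquad|DG(z)|\leq C.\]
Consider the operator $\psi\mapsto\psi\circ g-\psi$ on holomorphic functions. By Cauchy's estimate it multiplies the supremum norm by at most $CK\omega$, if the radius of the disc is reduced by $v/(2K\omega)$. Applying it repeatedly to $g(z)-z$, we see that the $k$-th forward difference $\delta_k$ of the sequence $x,g(x),g^2(x),\ldots$ satisfies
\[|\delta_k|\leq C_K\omega^{k-1}v\qquad(1\leq k\leq K).\]
Let
\[P_x(s)=x+\sum_{k=1}^K\binom sk\delta_k\]
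be the polynomial of degree at most $K$ with $P_x(i)=g^i(x)$ for $i=0,\ldots,K$, and put $X(x)=P_x'(0)$. The function $X$ is continuous, and $|X(x)-v|\leq C_K\omega v$. In particular $X\asymp\ell$. Moreover, $|P_x(s)-x|\leq v/\omega$ for $|s|\leq c_K/\omega$.

The function $G(P_x(s))-G(x)$ is therefore bounded by $Cv/\omega$ on $|s|\leq c_K/\omega$. On $[0,K]$ it differs from its Taylor polynomial of degree $K$ by at most $C_K\omega^Kv$. Since $G$ commutes with $g$, the polynomial $P_{G(x)}$ interpolates $G\circ P_x$ at $0,\ldots,K$. Comparing the derivatives at $0$ gives
\[|DG(x)X(x)-X(G(x))|\leq C_K\omega^Kv(x).\]
Hence the derivative of $\tau(x)=\int_x^{G(x)}dy/X(y)$ is at most $C_K\omega^K/\ell(x)$ in absolute value. As $\tau$ vanishes at the endpoints of each cell, we have $|\tau|\leq C_K\omega^K$. Finally, $|G(x)-x|\leq C\ell(x)|\tau(x)|$.
\end{proof}

\section{Slow passages and critical values}
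The entire function $f$ has at least one and at most $2N$ critical points modulo $1$. It has no finite asymptotic value. Indeed, suppose that $f$ stays bounded on a path tending to infinity. Then $\varphi(z)=-z+O(1)$ on this path, and so $|\operatorname{Im}z|\to\infty$ and $\varphi(z)\sim\mathrm{const}\cdot e^{\mp2\pi iNz}$. Comparing arguments shows that $\operatorname{Re}z$ is bounded, and comparing moduli then gives a contradiction. It follows that a local inverse of an iterate of $f$ extends univalently to any simply connected domain which contains no critical value of that iterate.

For $0\leq n\leq m-1$ put $\theta_n=\max_{\mathbb R}v_n/v_{n-1}$. From \eqref{vn} and $v_{-1}=1$ we get
\begin{equation}\label{theta}
\theta_n\leq C,\qquad M\leq C\theta_0\cdots\theta_{m-1}.
\end{equation}
Let $I=I(k,d_{n-1})$ be a $d_{n-1}$-block. We call
\[u(z)=\frac{g_n(x_k+|I|z)-(x_k+|I|z)}{|I|}\]
the {\it displacement function} of $I$. It is entire, and it is real and has no zero on $\mathbb R$. We have
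\begin{equation}\label{maxu}
\max_{[0,1]}|u|\geq c\,\theta_n.
\end{equation}
To see this, note that by \eqref{dist} and commutativity, the ratio $v_n/v_{n-1}$ changes by a bounded factor under $f^i+j$ for $0\leq i<q_n$, and under $g_{n-1}^{\pm1}$. By \eqref{gaps}, a bounded number of these maps brings any point into $I$.

Let $F=f^i+j$ with $0\leq i<q_n$ and $(i,j)\neq(0,0)$. It shifts the sequence $(x_k)$ by some $e$ with $|e|\geq d_{n-1}$. We claim that $|F(x)-x|\geq c|I|$ on $I$. If $|e|\geq2d_{n-1}$, then a $d_{n-1}$-block adjacent to $I$ separates $I$ from $F(I)$. Otherwise $DF\asymp1$ on $I$, and $I$ and $F(I)$ have disjoint interiors. The claim follows in both cases.

We now apply Lemma~\ref{complex} with $T=q_n$ and with $r$ a small multiple of $|I|$. This yields a constant $r_0>0$ such that
\begin{equation}\label{bounded}
|u(z)|\leq C\quad\text{if }\dist(z,[0,1])\leq r_0,
\end{equation}
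and such that for every $F$ as above,
\begin{equation}\label{separate}
|F(z)-z|\geq c|I|\quad\text{if }\dist(z,I)\leq r_0|I|.
\end{equation}

In a {\it sequence of displacement functions} $u_\nu$, all of $p/q$, $t$, $n$ and $I$ may depend on $\nu$. The next lemma rules out more than $2N$ approximate petals at one place.

\begin{lemma}\label{petal}
Let $u_\nu$ be a sequence of displacement functions, and let $\dist(z_\nu,[0,1])\leq r_0/2$. Let $r_\nu\in\mathbb C\setminus\{0\}$ and $\epsilon_\nu>0$ tend to zero, and suppose that
\[\frac{u_\nu(z_\nu+r_\nu w)}{r_\nu\epsilon_\nu}\to V(w)\]
locally uniformly on $\mathbb C$. Then $V(w)$ is neither $e^{-w}$ nor $-w^{k+1}$ with $k>2N$.
\end{lemma}

\begin{proof}
Suppose the contrary. The equation $\psi'=V(\psi)$ has the solutions
\[\psi_l(s)=\log s+2\pi il\quad\text{or}\quad\psi_l(s)=e^{2\pi il/k}(ks)^{-1/k}\qquad(0\leq l\leq2N),\]
respectively. They are univalent on the half-plane $\operatorname{Re}s>0$, have pairwise disjoint images, and tend to infinity as $s\to0$.

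In the affine coordinate $w$, the map $g_n$ takes the form $w\mapsto w+\epsilon_\nu(V(w)+o(1))$. By the convergence of Euler's method,
\begin{equation}\label{euler}
g_n^b(\psi_l(s))-\psi_l(s+b\epsilon_\nu)\to0,
\end{equation}
uniformly for $s$ in compact subsets of the half-plane and for integers $0\leq b\leq b_\nu:=\lfloor2/\epsilon_\nu\rfloor$.

Let $U=\{|s-3|<2\}$. We claim that for large $\nu$, each $\psi_l(U)$ contains a critical value of $g_n^{b_\nu}$. By \eqref{euler}, this map has a local inverse near $\psi_l(3)$ which converges to $\psi_l(s+2)\mapsto\psi_l(s)$. If the claim fails along a subsequence, the inverse extends to $\psi_l(U)$. The functions $s\mapsto g_n^{-b_\nu}(\psi_l(s+2))$ are then univalent on $|s-1|<2$ and converge to $\psi_l$ near $s=1$. By Koebe's distortion theorem they form a normal family. So $\psi_l$ extends holomorphically to $s=0$, which is false.

We return to the original coordinate. Modulo $1$, each critical value of $g_n^{b_\nu}$ is among the first $b_\nu q_n$ points of the $f$-orbit of one of at most $2N$ critical values of $f$. Hence there are $l\neq l'$ and points $y$, $y'$, corresponding to points of $\psi_l(U)$, $\psi_{l'}(U)$, such that
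\[y'=f^i(g_n^b(y))+j,\qquad0\leq b<b_\nu,\quad0\leq i<q_n,\quad j\in\mathbb Z.\]
By \eqref{euler}, the $w$-coordinate of $g_n^b(y)$ is within $o(1)$ of the compact set $\psi_l(\overline U+[0,2])$. Since $r_\nu\to0$, we obtain $|y'-g_n^b(y)|=o(|I|)$. Now \eqref{separate} forces $i=j=0$, that is, $y'=g_n^b(y)$. This is impossible, because $\psi_l(\overline U+[0,2])$ and $\psi_{l'}(\overline U)$ are disjoint.
\end{proof}

\begin{lemma}\label{shape}
For every displacement function $u$ there is a non-empty set $Y\subset\mathbb R$ of at most $C$ points such that
\[|u(x)|\geq c\,\theta_n\dist(x,Y)^{2N}\quad\text{for all }x\in[0,1].\]
\end{lemma}

\begin{proof}
For $x\in[0,1]$, the function $\Phi(\rho)=\log\max_{|z-x|=e^\rho}|u(z)|$ is convex and non-decreasing. Let $\Phi'$ be its right derivative, and put $\rho_0=\log(r_0/4)$. We first show that
\begin{equation}\label{doubling}
\Phi'(\rho_0)\leq C,
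\end{equation}
by the Wiman--Valiron method in the form due to Macintyre \cite{Mac38}.

Suppose that $\alpha_0=\Phi'(\rho_0)\to\infty$ along a sequence of pairs $(u,x)$. Put $\delta=\alpha_0^{-1/3}$ and $\alpha_k=\alpha_0(1+\delta)^k$, and let
\[\rho_k=\inf\{\rho\geq\rho_0\colon\Phi'(\rho)\geq\alpha_k\}\in[\rho_0,\infty].\]
We have $\sum_k1/(\delta\alpha_k)\leq2\delta$, while $\rho_k\to\infty$ as $k\to\infty$. So there is a first $k$ with $\rho_{k+1}-\rho_k\geq1/(\delta\alpha_k)$. Put $\alpha=\alpha_k$ and $\rho=\rho_k+1/(2\delta\alpha)$. Then $\rho-\rho_0\to0$ along the sequence, and $\alpha\leq\Phi'\leq(1+\delta)\alpha$ at all points closer than $1/(2\delta\alpha)$ to $\rho$.

Let $z$ be a maximum point of $|u|$ on $|z-x|=e^\rho$. On $|w|<1/(2\delta)$ the function
\[e^w\,u\bigl(x+(z-x)e^{-w/\alpha}\bigr)/u(z)\]
is bounded by $e^{\delta|w|}$, and it equals $1$ at $w=0$. By the maximum principle it converges to $1$ locally uniformly. With $r=-(z-x)/\alpha$ we obtain $u(z+rw)/u(z)\to e^{-w}$. Convexity and \eqref{bounded} give $|u(z)|\leq Ce^{-\alpha}$, so that $\epsilon=|u(z)/r|\to0$. Let $\beta\in[0,2\pi)$ be the argument of $u(z)/r$. Then
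\[\frac{u(z+i\beta r+rw)}{r\epsilon}\to e^{-w},\]
contrary to Lemma~\ref{petal}. This proves \eqref{doubling}.

Let $\Omega$ be the open $r_0/4$-neighborhood of $[0,1]$, and let $\|u\|=\sup_\Omega|u|$. By \eqref{doubling}, the maxima of $|u|$ on the discs of radii $r_0/8$ and $r_0/4$ about any $x\in[0,1]$ are comparable. Passing along a chain of such discs, we see that all these maxima are comparable to $\|u\|$. Thus the functions $u/\|u\|$ form a normal family on $\Omega$, none of whose limits vanishes identically.

Let $V=\lim u_\nu/\|u_\nu\|$ be such a limit. It does not change sign on $\Omega\cap\mathbb R$, and so its real zeros have even order. Suppose that a zero $x\in[0,1]$ has order greater than $2N$. Then $V(x+w)=bw^{k+1}+\cdots$ with $b\neq0$ and $k>2N$. Choose $r_\nu\to0$ sufficiently slowly, with $br_\nu^k$ real and negative, and put $\epsilon_\nu=\|u_\nu\|\,|br_\nu^k|$. Then $\epsilon_\nu\to0$ and $u_\nu(x+r_\nu w)/(r_\nu\epsilon_\nu)\to-w^{k+1}$, again contrary to Lemma~\ref{petal}. Hence all zeros of $V$ in $[0,1]$ have order at most $2N$.

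By Hurwitz's theorem, near each of these zeros $u_\nu/\|u_\nu\|$ is the product of a monic polynomial of degree at most $2N$ and a function bounded away from zero uniformly in large $\nu$. Let $Y_\nu$ consist of $0$ and the real parts of the roots of these polynomials. Since $\|u_\nu\|\geq c\theta_n$ by \eqref{maxu}, the conclusion of the lemma holds for all large $\nu$, with constants depending only on $V$. Every sequence of displacement functions has a subsequence to which this argument applies. So the constants can be chosen uniformly.
\end{proof}

\begin{lemma}\label{run}
Let $0\leq n\leq m-1$. Every $d_{n-1}$-block $I$ contains at least $c\,a_{n+1}$ consecutive $d_n$-blocks whose total length is at most $C(\theta_na_{n+1})^{-\gamma}|I|$. Moreover,
\begin{equation}\label{sigma}
c^mq^{2+\gamma}M\leq\sigma\leq C^mq^3.
\end{equation}
\end{lemma}

\begin{proof}
Write $a=a_{n+1}$. If $a$ is bounded by a constant, then a single block suffices because $\theta_n\leq C$. So let $a$ be large. Rescale $I=I(k,d_{n-1})$ to $[0,1]$, and consider the $a$ blocks $I(k+id_n,d_n)$, $0\leq i<a$.

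Let $Y$ be as in Lemma~\ref{shape}, and let $Y_\delta$ be its $\delta$-neighborhood. At most $C$ of the blocks meet $\partial Y_\delta$. By \eqref{vn}, the integral of $1/|u|$ over each block is at least $c$. On the other hand,
\[\int_{[0,1]\setminus Y_\delta}\frac{dx}{|u(x)|}\leq\frac C{\theta_n\delta^{2N-1}}.\]
Take for $\delta$ a large constant multiple of $(\theta_na)^{-\gamma}$. Then at least $a/2$ of the blocks are contained in $Y_\delta$. This set has at most $C$ components, each of length at most $C\delta$, and the first assertion follows.

By the Cauchy--Schwarz inequality, the first assertion implies
\[\sum_{i<a}\frac1{|I(k+id_n,d_n)|}\geq\frac{c\,a^2(\theta_na)^\gamma}{|I(k,d_{n-1})|}.\]
Put $\sigma_n=\sum_{k=0}^{q-1}1/|I(k,d_n)|$. Summing over $k$ gives $\sigma_n\geq c\,a_{n+1}^{1+\gamma}\theta_n^\gamma\sigma_{n-1}$. We have $\sigma_{-1}=q$ and $\sigma_{m-1}=\sigma$. So \eqref{prod} and \eqref{theta} yield $\sigma\geq c^mq^{2+\gamma}M^\gamma\geq c^mq^{2+\gamma}M$.

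For the upper bound, let $x\in[0,1]$ and suppose that $\epsilon=|u(x)|$ is small. The function $u$ has constant sign on $\mathbb R$, and $|D^2u|\leq C$ near $[0,1]$ by \eqref{bounded}. Taylor's formula at $x\pm\sqrt\epsilon$ gives $|Du(x)|\leq C\sqrt\epsilon$. Hence $|u|\leq C\epsilon$ on a subinterval of $[0,1]$ of length $\sqrt\epsilon$. This subinterval is covered by at most $a+1$ rescaled $d_n$-blocks, each of length at most $C\epsilon$ by \eqref{vn}. Thus $\epsilon\geq ca^{-2}$. We have shown that $v_n\geq c\,a_{n+1}^{-2}v_{n-1}$ on $\mathbb R$. Therefore $\min\ell\geq c^mq^{-2}$ and $\sigma\leq C^mq^3$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{width}}
We begin by deducing Theorem~\ref{main} from Theorem~\ref{width} with $\gamma=1$. Let $s>1/3$. By \eqref{prod},
\[\sum_{p/q\in(0,1)}|W(p/q)|^s\leq C_A^s\sum_{m\geq1}\Bigl(A^{-s}\sum_{a\geq1}a^{-3s}\Bigr)^m,\]
which is finite for large $A$. For $s\leq1/3$, the fractions $1/q$ alone give a divergent series. The convergence implies $\Delta(\epsilon)\leq C_s\epsilon^{1-s}$ for every $s\in(1/3,1)$.

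For the opposite estimate, fix $m\geq1$. Put $Q=C\epsilon^{-1/3}$, with $C$ so large that $|W(p/q)|<\epsilon$ whenever $q>Q$. Choose $a_1,\ldots,a_{m-1}\leq Q^{1/m}$ freely, and then choose $a_m$ with $Q<a_1\cdots a_m\leq2Q$. For small $\epsilon$ this gives at least a constant multiple of $Q(\log Q)^{m-1}$ fractions of length $m$, all with $Q<q\leq2^{m+1}Q$. Hence
\[\liminf_{\epsilon\to0}\frac{\Delta(\epsilon)}{\epsilon^{2/3}|\log\epsilon|^{m-1}}>0.\]
Since $m$ is arbitrary, Theorem~\ref{main} follows.

We turn to Theorem~\ref{width}. Write $W(p/q)=[t_-,t_+]$, and indicate the dependence on $t$ by a subscript. We have $G_{t_-}\leq\mathrm{id}\leq G_{t_+}$ on $\mathbb R$.

For the upper bound, let $x$ be a real fixed point of $G_{t_+}$. With $g_t$ the map in \eqref{g}, put
\[y(t)=\frac{x-G_t(x)}{g_t(x)-x}\qquad(t_-\leq t\leq t_+).\]
Both $G_t(x)$ and $g_t(x)$ are strictly increasing in $t$. So $y>0$ for $t<t_+$, and \eqref{speed}, \eqref{g} and \eqref{sigma} give
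\[-y'(t)\geq\frac{\partial_tG_t(x)}{g_t(x)-x}\geq c^mq^{2+\gamma}M_t.\]
Lemma~\ref{flat} with $K=2$ gives $M_t\geq c\sqrt{y(t)}$. Therefore $-(\sqrt y)'\geq c^mq^{2+\gamma}$ on $[t_-,t_+)$. We integrate, and then use Lemma~\ref{flat} with an arbitrary $K$ together with \eqref{decay}:
\[|W(p/q)|\leq C^mq^{-2-\gamma}\sqrt{y(t_-)}\leq C_K\,(C\lambda^{K/2})^mq^{-2-\gamma}.\]
Choosing $K$ with $C\lambda^{K/2}\leq1/A$ proves the upper bound.

For the lower bound, we claim that for each $m\geq0$ there is $\beta_m>0$ such that
\begin{equation}\label{claim}
\max_{x\in\mathbb R}|f_t^q(x)-p-x|\geq\beta_m
\end{equation}
for every $p/q\in[0,1]$ of length at most $m$ and every $t\in W(p/q)$. Granting this, take a point $x$ at which the maximum is attained for $t=t_+$. By \eqref{speed},
\begin{equation}\label{lower}
\beta_m\leq G_{t_+}(x)-G_{t_-}(x)\leq C\,|W(p/q)|\sup_{t\in W(p/q)}\sigma_t.
\end{equation}
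The lower bound in Theorem~\ref{width} now follows from \eqref{sigma}.

The same inequality settles the example $\varphi(x)=\kappa\sin^{2N}\pi x$ from the introduction. For $t\in W(1/q)$ we have $0<t<1$, and all cells have length at least $t$. The cells which meet $[0,t^{1/(2N)}]$ have length at most $Ct$, and so $t^{1/(2N)}\leq Cqt$. Thus $\sigma_t\leq q/t\leq Cq^{2+\gamma}$, and \eqref{lower} gives $|W(1/q)|\geq cq^{-2-\gamma}$. Summing as at the beginning of this section, we find the fat fractal exponent $1-1/(2+\gamma)=2N/(4N-1)$.

It remains to prove \eqref{claim}, which we do by induction on $m$. For $m=0$ it holds because $\varphi$ is not constant. Let $p/q$ have length $m\geq1$, and let $t\in W(p/q)$. The function $v_{m-1}$ decreases pointwise as $t$ moves to the nearest endpoint of $W(p_{m-1}/q_{m-1})$. Hence $M\geq c\beta_{m-1}$ by \eqref{vn}.

Suppose that $\max_{\mathbb R}|G-\mathrm{id}|\to0$ along a sequence of fractions of length $m$ and parameters in their tongues. From now on, constants may depend on this sequence. By the preceding paragraph and \eqref{theta},
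\begin{equation}\label{definite}
M\geq c,\qquad\theta_n\geq c\quad(0\leq n\leq m-1).
\end{equation}
We have $q\to\infty$, since otherwise a limit parameter would satisfy $f_t^q=\mathrm{id}+p$, whereas $f_t$ has critical points in $\mathbb C$. After passing to a subsequence, there is a fixed $n$ such that $a_{n+1}\to\infty$ while the later partial quotients stay bounded. Then $q\leq Ca_{n+1}q_n$.

Take any $d_{n-1}$-block $I$. By Lemma~\ref{run} and \eqref{definite}, it contains $d_n$-blocks $J,g_n(J),\ldots,g_n^{L-1}(J)$ of total length $o(|I|)$, where $ca_{n+1}\leq L\leq a_{n+1}$. Put $T=Lq_n$, so that $cq\leq T\leq q$. Applying \eqref{dist} to $I$, we get $\sum_{i<T}|f^i(J)|\to0$. Let $[x,x+\ell]$ be a cell in $J$. Then
\begin{equation}\label{small}
\ell\sum_{i<T}Df^i(x)\to0.
\end{equation}

Fix $R>1$. We show that the number of critical values of $G$ in the disc $|z-x|\leq2R\ell$ stays bounded. Let $F=f^i+j$ with $0\leq i<T$ and $(i,j)\neq(0,0)$. Then $F$ has no real fixed point, and $|F(x)-x|\geq c\ell$. By \eqref{small} and Lemma~\ref{complex} with $r=8R\ell$, eventually $|F(z)-z|\geq c\ell$ on the disc, for all such $F$. The critical values of $G$ are among the points $f^i(\zeta)+j$, where $0\leq i<q$, $j\in\mathbb Z$, and $\zeta$ is one of at most $2N$ critical values of $f$. Divide the range of $i$ into a bounded number of intervals, each containing at most $T$ integers. For a fixed $\zeta$ and a fixed interval, the corresponding points in the disc are at mutual distances at least $c\ell$. So their number is bounded.

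Let $\widetilde G$ denote $G$ in the coordinate $w=(z-x)/\ell$. Choose $0\leq i_0<q$ such that $f^{i_0}$ maps $[x,x+\ell]$ onto a cell of length $M$. This map commutes with $G$ and has bounded distortion on the cell. Hence
\[\max_{[0,1]}|\widetilde G-\mathrm{id}|\leq\frac CM\max_{\mathbb R}|G-\mathrm{id}|\to0.\]
By Lemma~\ref{schwarz}, the maps $\widetilde G$ are uniformly bounded on a fixed small disc about $0$. By Vitali's theorem they converge to the identity there.

Pass to a subsequence along which the critical values of $\widetilde G$ in $|w|\leq2R$ accumulate only on a finite set $Z$. Choose $R'\in(R,2R)$ such that the circle $|w|=R'$ avoids $Z$. Each point of this circle can be joined to the small disc by a segment which avoids $Z$. The local inverse of $\widetilde G$ at the inner end of the segment extends univalently to a fixed thin neighborhood of the segment. By the theorems of Koebe and Vitali, it converges to the identity there. Thus $\widetilde G\to\mathrm{id}$ uniformly on the circle $|w|=R'$. Since $\widetilde G$ is entire, the same holds inside the circle.

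It follows that $G$, and hence $f^{i_0+1}$, is eventually univalent on the disc $|z-x|<R\ell$. By Koebe's one-quarter theorem and \eqref{definite}, the image of this disc under $f^{i_0}$ contains a disc of radius $cR$ centered on the real line, with $c$ independent of $R$. For large $R$ the latter disc contains a critical point of $f$, a contradiction. This establishes \eqref{claim}, and with it Theorems~\ref{width} and \ref{main}. \qed

\end{document}
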